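\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Dv}{\mathrm{Div}}
\newcommand{\cdv}{\mathrm{cdiv}}
\newcommand{\Ball}{\mathrm{B}}
\newcommand{\calA}{\mathcal A}
\newcommand{\calN}{\mathcal N}
\newcommand{\calS}{\mathcal S}
\newcommand{\calT}{\mathcal T}

\begin{document}

\title{Divergence, isoperimetry and percolation in graphs and groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Benjamini and Schramm asked whether every graph of isoperimetric dimension greater than one has critical probability $p_c<1$. We answer this positively, for bond percolation on all locally finite graphs and for site percolation on graphs of bounded degree. It suffices that the isoperimetric profile $\psi$ satisfies $\sum 1/(n\psi(n))<\infty$. This test is sharp, even among subgraphs of $\ZZ^2$. In particular, a logarithmic profile is not enough.

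The proof uses a way of counting cuts in graphs without bottlenecks, suggested by the Dru\c tu--Mozes--Sapir description of asymptotic cut-points in terms of divergence. Applied to the divergence itself, this counting shows that the uniqueness threshold $p_u$ is less than $1$ for every one-ended finitely generated group with divergence $O(n^\alpha)$, $\alpha<2$, and so for every one-ended group satisfying a law. We obtain the same conclusion for all one-ended torsion-free groups and all infinite finitely generated torsion groups. No finite presentation is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The two thresholds}

Let $\Gamma$ be an infinite, connected, locally finite graph. In Bernoulli bond percolation, each edge is independently \emph{open} with probability $p$ and \emph{closed} otherwise. The components of the open subgraph are called \emph{clusters}. The threshold $p_c$ is the infimum of the $p$ for which an infinite cluster almost surely exists, and $p_u$ is the infimum of the $p$ for which there is almost surely exactly one. For example, the line has $p_c=1$, the grid $\ZZ^2$ has $p_c=p_u=1/2$, and the $3$-regular tree has $p_c=1/2$ and $p_u=1$.

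For a set of vertices $A$, let $\partial A$ be the set of edges with exactly one endpoint in $A$. The \emph{isoperimetric profile} of $\Gamma$ is
$$\psi(x)=\min\{|\partial A| : x\le |A|<\infty\},\qquad x>0 .$$
The \emph{isoperimetric dimension} is the supremum of the $d$ such that $\psi(n)\ge cn^{(d-1)/d}$ for some $c>0$ and all $n$. In 1996 Benjamini and Schramm \cite[Questions 2 and 3]{BS} posed the following problems.

\begin{itemize}
\item[(A)] Does isoperimetric dimension greater than $1$ imply $p_c<1$?
\item[(B)] Which general conditions imply $p_u<1$? In particular, does this inequality hold for transitive graphs with one end?
\end{itemize}

Question (A) was answered positively in \cite{BS} for non-amenable graphs. Kozma \cite{Koz} treated a class of planar graphs of polynomial growth, and Teixeira \cite{Tei} treated graphs of polynomial growth with a stronger, local, isoperimetric inequality. Duminil-Copin, Goswami, Raoufi, Severo and Yadin \cite{DGRSY} proved that $p_c<1$ for graphs of bounded degree and dimension greater than $4$. They deduced that $p_c<1$ for every Cayley graph of a group which is not virtually cyclic. The best general result we know of is due to Easo, Severo and Tassion \cite{EST}. They bound the number of minimal cutsets exponentially in every uniformly transient graph, which covers dimension greater than $2$. The last two proofs rely on transience, which can fail in dimensions between $1$ and $2$.

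For Question (B), Babson and Benjamini \cite{BB} proved that $p_u<1$ for one-ended finitely presented groups, and Tim\'ar \cite{Tim} gave a short proof using the cycle space mod $2$. Both proofs show that minimal cutsets are coarsely connected, which can fail without finite presentability \cite{Tim}. Lyons and Schramm \cite{LS} treated Kazhdan groups and wreath products with finite lamp groups. Products and amenable graphs are also understood. The introduction of \cite{HP} has a recent list of the known cases.

\subsection{Divergence, cut-points and bottlenecks}

Both questions ask whether a graph without narrow bottlenecks stays well connected after a few random edges are removed. Our starting point is the way Dru\c tu, Mozes and Sapir \cite{DMS} measure bottlenecks. The \emph{divergence} $\Dv(n)$ is the length needed to join two points at distance at most $n$ while avoiding a large ball about a third point. They proved that the asymptotic cones of a finitely generated group have no cut-points exactly when its divergence is linear. So the absence of bottlenecks provides a short detour around every ball, at every scale.

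We use detours to count cuts. Suppose that we know a finite part of a minimal cut. A detour around that part has to cross the cut again, so it gives a list of candidates for one more edge. The list is long only when the known part looks like a whole cut up to a large scale. The main observation is that \emph{the difference of two such parts also looks like a cut}, so that, in the absence of bottlenecks, it has many edges. Hence long lists are rare, and $n$ edges of the cut can be guessed with probability $e^{-O(n)}$.

The same observation works when scale is measured by volume instead of distance. The profile $\psi$ then takes the place of the divergence, and the guessing is done by random contractions.

\subsection{The main results of the paper}

Our first result answers Question (A). A \emph{minimal cutset around} a vertex $o$ is a minimal set of edges whose removal leaves $o$ in a finite component.

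\begin{theorem}[See Theorem \ref{th:iso}]\label{mainA}
Let $\Gamma$ be an infinite, connected, locally finite graph with
\begin{equation}\label{test}
\sum_{n\ge1}\frac1{n\,\psi(n)}<\infty .
\end{equation}
Then there is $C$ such that around each vertex there are at most $C^n$ minimal cutsets of size $n$, and $p_c(\Gamma)<1$. In particular, this holds if the isoperimetric dimension of $\Gamma$ is greater than $1$.
\end{theorem}

The outer vertex boundary of a set is no larger than its edge boundary, so the theorem also applies when the dimension is defined by vertex boundaries. For graphs of bounded degree the inequality $p_c<1$ passes from bond to site percolation \cite{GS}. We do not treat site percolation with unbounded degrees.

Wedges of logarithmic width in $\ZZ^2$ have $p_c<1$ \cite[\S 11.5]{Gri}, so one might expect $\psi(n)\ge c\log n$ to be sufficient. It is not, and neither is $\psi(n)\ge c\log n\log\log n$.

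\begin{theorem}[See Section \ref{sec6}]\label{mainB}
Let $f\colon[1,\infty)\to[1,\infty)$ be non-decreasing, with $f(x^2)\le Kf(x)$ for some $K$ and all $x$. If $\sum_n 1/(nf(n))=\infty$, then some infinite connected subgraph of $\ZZ^2$ has $p_c=1$ and $\psi\ge cf$ for a constant $c>0$.
\end{theorem}

The idea of counting cuts by the probability that they survive random contractions is due to Karger, see \cite{KS}. Always merging a smallest class is the familiar device of union by size. What we add is the estimate of the survival probability in terms of $\psi$.

The next theorem concerns Question (B). It needs no symmetry of the graph.

\begin{theorem}[See Theorem \ref{th:bonds} and Corollary \ref{cor:div}]\label{mainC}
Let $\Gamma$ be a one-ended graph with $\Dv(n)=O(n^\alpha)$ for some $\alpha<2$. Then for all $p$ close enough to $1$ there is almost surely at most one infinite cluster.
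\end{theorem}

\subsection{Applications to finitely generated groups}

The proof of Theorem \ref{mainC} uses only a mod $2$ version of the divergence, which can be much smaller than $\Dv$. We show that it is at most linear in every finitely generated torsion-free group, and obtain the following.

\begin{theorem}[See Section \ref{sec4}]\label{mainD}
Let $G$ be a one-ended finitely generated group. Every Cayley graph of $G$ has $p_u<1$ in each of the following cases.
\begin{enumerate}
\item The divergence of $G$ is $O(n^\alpha)$ with $\alpha<2$. This includes the groups without cut-points in their asymptotic cones, and so the groups satisfying a non-trivial law.
\item $G$ is a torsion group or, more generally, a quotient of a finitely presented group with Serre's property FA.
\item The finite subgroups of $G$ have bounded order. This includes torsion-free groups and linear groups in characteristic $0$.
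\end{enumerate}
\end{theorem}

Thus Question (B) has a positive answer in these classes. We make no claim about other one-ended groups.

The proof of (3) follows the scheme of Delzant's theorem on finitely presented covers of freely indecomposable groups, which extends work of Scott (see \cite{Swa}). We replace the Scott complexity by a von Neumann dimension, in the spirit of Linnell's accessibility theorem \cite{Lin}.

Sections \ref{sec5} and \ref{sec6} are logically independent of Sections \ref{sec3} and \ref{sec4} and of the results of \cite{DMS}. We treat the divergence first because the counting is simplest there.

\section{General preliminaries}

\subsection{Cuts and cycles}

Unless they are trees acted on by a group, our graphs are connected and locally finite, with multiple edges allowed but no loops. The graph $\Gamma$ is always infinite, and $V$ is its vertex set. A set of vertices is \emph{connected} if the subgraph it spans is. We write $\Ball(c,r)$ for the subgraph spanned by the vertices at distance at most $r$ from $c$.

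A \emph{cut} is a set of the form $\partial A$ with $A\subseteq V$. It may be empty or infinite. A set of edges is a cut if and only if it meets every cycle in an even number of edges. In particular, a sum mod $2$ of finitely many cuts is a cut. We often use the fact that a closed walk of length at most $L$ is a sum mod $2$ of cycles of length at most $L$.

A \emph{bond} is a non-empty cut $\partial A$ such that $A$ and $V\setminus A$ are both connected. A finite connected set $A$ is \emph{solid} if all components of $V\setminus A$ are infinite. A set of edges is \emph{closed} if all its edges are closed.

\begin{lemma}\label{basic}
\begin{enumerate}
\item A non-empty proper subset of a bond is not a cut.
\item If $\Gamma$ has one end and there are two infinite clusters, then there is a closed infinite bond.
\item Every minimal cutset around $o$ is the boundary of a solid set containing $o$. If the cluster of $o$ is finite, then some solid set containing $o$ has closed boundary.
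\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\partial A$ is a bond and $\partial B\subseteq\partial A$, then the indicator function of $B$ is constant on $A$ and on $V\setminus A$. So $\partial B$ is empty or equal to $\partial A$.

(2) Let $K_1,K_2$ be distinct infinite clusters, and let $B$ be the component of $V\setminus K_1$ containing $K_2$. Every component of $V\setminus K_1$ is adjacent to $K_1$, so $V\setminus B$ is connected. Thus $\partial B\subseteq\partial K_1$ is a closed bond. Both its sides are infinite and $\Gamma$ has one end, so it is infinite.

(3) If $K$ is finite and connected, then the union $A$ of $K$ and the finite components of $V\setminus K$ is solid, and $\partial A\subseteq\partial K$. Apply this to the component of $o$ after the cutset is removed, or to the cluster of $o$.
\end{proof}

\subsection{The divergence}

Let $a,b,c$ be vertices with $r=\dist(c,\{a,b\})>0$. Consider the length of a shortest path from $a$ to $b$ all of whose vertices are at distance at least $r/2-2$ from $c$. It is infinite if there is no such path. We define $\Dv(n)$ as the supremum of these lengths over all triples with $\dist(a,b)\le n$. This is the function $\Dv_2(n;\frac12)$ of \cite{DMS}, restricted to vertices. For a one-ended group, a bound $\Dv(n)=O(n^\alpha)$ with $\alpha\ge1$ does not depend on the finite generating set \cite[\S 3.1]{DMS}.

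\begin{theorem}\label{wide}
Let $G$ be a finitely generated group.
\begin{enumerate}
\item \cite[Proposition 1.1]{DMS} No asymptotic cone of $G$ has a cut-point if and only if $\Dv(n)=O(n)$.
\item \cite{DS} If $G$ satisfies a non-trivial law and is not virtually cyclic, then no asymptotic cone of $G$ has a cut-point.
\end{enumerate}
\end{theorem}

\section{Divergence and infinite bonds}\label{sec3}

In this section we give a test which excludes closed infinite bonds, and then we check it in terms of divergence.

\subsection{Local cuts}

\begin{definition}
An \emph{$L$-local cut} is a finite set of edges which meets every cycle of length at most $L$ in an even number of edges. It is \emph{false} if it is not a cut. We denote by $\mu(L)$ the least size of a false $L$-local cut, with $\mu(L)=\infty$ if there is none.
\end{definition}

The function $\mu$ is non-decreasing. For each finite set of edges $W$ which is not a cut, fix a shortest cycle $\gamma(W)$ meeting $W$ in an odd number of edges, and let $L(W)$ be its length. Then $W$ is an $L$-local cut exactly when $L<L(W)$.

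\begin{theorem}\label{th:bonds}
Suppose that
$$\sigma=\sum_{L\ge1}\frac1{L\,\mu(L)}<\infty$$
and that $1-p<e^{-\sigma}$. Then almost surely no infinite bond is closed. If moreover $\Gamma$ has one end, then almost surely there is at most one infinite cluster.
\end{theorem}

\begin{proof}
Fix an edge $e_0$ and $n\ge1$. For a sequence of distinct edges $e_0,\dots,e_n$ put $W_t=\{e_0,\dots,e_{t-1}\}$, with $W_0=\emptyset$. Call the sequence a \emph{search} if for each $t=1,\dots,n$ the set $W_t$ is not a cut and $e_t$ lies on $\gamma(W_t)$. Its \emph{weight} is $\prod_{t=1}^n L(W_t)^{-1}$. Given $W_t$, there are at most $L(W_t)$ choices for $e_t$. So the weights of all searches add up to at most $1$.

Let $\Pi$ be an infinite bond containing $e_0$. By Lemma \ref{basic}(1), a non-empty finite set $W\subset\Pi$ is not a cut. The cycle $\gamma(W)$ meets $W$ an odd number of times and $\Pi$ an even number of times, so it contains an edge of $\Pi\setminus W$. Therefore $\Pi$ contains a search $e_0,\dots,e_n$.

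We estimate the weight of this search. Fix $L$, let $t_1<\dots<t_k$ be the indices $t\in\{1,\dots,n\}$ with $L(W_t)>L$, and put $t_0=0$. All the sets $W_{t_i}$ are $L$-local cuts, and hence so are the differences $W_{t_i}\setminus W_{t_{i-1}}$. These differences are false by Lemma \ref{basic}(1). Thus $t_i-t_{i-1}\ge\mu(L)$, and $k\le n/\mu(L)$. It follows that
$$\sum_{t=1}^n\log L(W_t)\le\sum_{t=1}^n\ \sum_{1\le L<L(W_t)}\frac1L\le\sum_{L\ge1}\frac{n}{L\,\mu(L)}=\sigma n .$$

So every infinite bond through $e_0$ contains a search of weight at least $e^{-\sigma n}$. There are at most $e^{\sigma n}$ such searches. The probability that one of them is closed is at most $e^{\sigma n}(1-p)^{n+1}$, which tends to $0$ as $n\to\infty$. There are countably many choices of $e_0$, so the first statement follows. The second follows from Lemma \ref{basic}(2).
\end{proof}

\subsection{The cycle divergence}

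\begin{definition}
For an integer $r\ge1$, the \emph{cycle divergence} $\cdv(r)$ is the supremum of $L(W)$ over all sets of edges $W$ which lie in a ball of radius $r$ and are not cuts. It is $0$ if there are no such sets.
\end{definition}

\begin{lemma}\label{compare}
$\cdv(r)\le\Dv(4r+12)+4r+13$.
\end{lemma}

\begin{proof}
Put $s=2r+6$ and $D=\Dv(2s)$, and assume that $D<\infty$. Let $W$ be a set of edges in $\Ball(c,r)$, and let $\gamma$ be a cycle meeting $W$ an odd number of times. Every excursion of $\gamma$ outside $\Ball(c,s)$ joins two vertices at distance exactly $s$ from $c$. Replace it by a path of length at most $D$ whose vertices are at distance at least $s/2-2=r+1$ from $c$. Neither the excursion nor the new path has an edge in $W$. We obtain a closed walk in $\Ball(c,s+D/2)$ which crosses $W$ an odd number of times.

Choose a geodesic $[c,x]$ for each vertex $x$. The walk is the sum mod $2$, over its edges $xy$, of the closed walks formed by $[c,x]$, $xy$ and $[y,c]$. Each of these has length at most $2s+D+1$, and one of them crosses $W$ an odd number of times. Hence $L(W)\le 2s+D+1$.
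\end{proof}

\begin{lemma}\label{doubling}
Suppose that $\cdv$ takes finite values. Put $r_0=1$ and $r_{k+1}=3r_k+\cdv(2r_k)$. Then $\mu(r_k)\ge2^k$ for all $k$.
\end{lemma}

\begin{proof}
Let $W$ be a false $r_k$-local cut of least size, if one exists. No non-empty subset $W'\subseteq W$ is a cut, since otherwise $W\setminus W'$ would be a smaller false $r_k$-local cut. We show by induction on $i\le k$ that for every endpoint $c$ of an edge of $W$, the ball $\Ball(c,r_i)$ contains at least $2^i$ edges of $W$. This is clear for $i=0$.

Let $i<k$, and let $W'$ be the set of edges of $W$ in $\Ball(c,2r_i)$. It is not a cut, and $L(W')\le\cdv(2r_i)\le r_k$. So $\gamma(W')$ meets $W$ an even number of times, and therefore contains an edge of $W\setminus W'$. This edge has an endpoint $c'$ with
$$2r_i<\dist(c,c')\le 2r_i+\cdv(2r_i).$$
The balls $\Ball(c,r_i)$ and $\Ball(c',r_i)$ are disjoint and lie in $\Ball(c,r_{i+1})$. Each of them contains at least $2^i$ edges of $W$.
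\end{proof}

\begin{cor}\label{cor:div}
If $\cdv(r)=O(r^\alpha)$ for some $\alpha<2$, then $\sigma<\infty$. In particular, $\sigma<\infty$ if $\Dv(n)=O(n^\alpha)$ for some $\alpha<2$.
\end{cor}

\begin{proof}
We may assume that $\alpha>1$. Then $\log r_{k+1}\le\alpha\log r_k+O(1)$, so $\log r_k=O(\alpha^k)$. By Lemma \ref{doubling},
$$\sigma\le\sum_{k\ge0}2^{-k}\sum_{r_k\le L<r_{k+1}}\frac1L\le\sum_{k\ge0}2^{-k}(1+\log r_{k+1})<\infty .$$
The second statement follows from Lemma \ref{compare}.
\end{proof}

Together with Theorem \ref{th:bonds}, this proves Theorem \ref{mainC}.

\begin{remark}
In a finitely presented group, $\cdv$ is bounded by the length of the longest defining relator. So we recover the theorem of Babson and Benjamini \cite{BB}.
\end{remark}

\section{Local cuts in groups and actions on trees}\label{sec4}

Let $G$ be an infinite group with a finite generating set $X$, where $1\notin X$. Its Cayley graph $\Gamma$ has an edge $(g,s)$ from $g$ to $gs$ for each $g\in G$ and $s\in X$. In this section we prove the following statement and deduce Theorem \ref{mainD}.

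\begin{theorem}\label{th:linear}
Suppose that $G$ is a quotient of a finitely presented group with property FA, or that the finite subgroups of $G$ have bounded order. Then $\cdv(r)\le4r$ for all large $r$.
\end{theorem}

\subsection{Finitely presented covers}

Let $F$ be the free group on $X$ and let $\phi\colon F\to G$ be the natural map. By a \emph{relator} we mean any element of $\ker\phi$. Let $G_R$ be the quotient of $F$ by all relators of length at most $R$. Let $\Gamma_R$ be its Cayley graph, and let $\pi\colon\Gamma_R\to\Gamma$ be the covering map.

Closed walks of length at most $R$ in $\Gamma$ lift to closed walks. Hence distinct vertices in a fibre of $\pi$ are at distance greater than $R$. Also, every cycle in $\Gamma_R$ is a sum mod $2$ of closed walks of length at most $R$.

\begin{lemma}\label{lift}
Let $R=4r$ with $r\ge1$, and let $W$ be an $R$-local cut contained in a ball $\Ball(c,r)$ of $\Gamma$. Then there is $U\subseteq G_R$ such that $\pi$ maps $\partial U$ bijectively onto $W$.
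\end{lemma}

\begin{proof}
Choose $\tilde c$ over $c$, and let $\widetilde W$ be the set of edges of $\Ball(\tilde c,r)$ which lie over $W$. Each edge of $W$ lies on a closed walk of length at most $2r+1$ based at $c$, so it has a lift in $\widetilde W$. This lift is unique because $2r\le R$. Thus $\pi^{-1}(W)$ is the union of the translates $h\widetilde W$, where $h$ ranges over the kernel of $G_R\to G$.

If a closed walk of length at most $R$ meets both $\widetilde W$ and $h\widetilde W$, then $\dist(\tilde c,h\tilde c)\le2r+R/2=R$, so $h=1$. Consequently such a walk either misses $\widetilde W$, or crosses it as many times as its projection crosses $W$. In both cases the number of crossings is even. So $\widetilde W$ is a cut.
\end{proof}

To prove Theorem \ref{th:linear} we have to show that, for large $r$, every $W$ as in Lemma \ref{lift} is a cut.

\begin{proof}[Proof of Theorem \ref{th:linear} in the case of property FA]
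An epimorphism from a finitely presented group onto $G$ lifts to an epimorphism onto $G_R$ for all large $R$. So $G_R$ has property FA for large $R$, and by Stallings' theorem \cite{Sta} it has at most one end. The set $U$ of Lemma \ref{lift} has finite boundary. Passing to its complement if necessary, we may therefore assume that $U$ is finite. Then $W$ is the sum mod $2$ of the cuts $\partial\{\pi(x)\}$, $x\in U$, and so it is a cut.
\end{proof}

\subsection{Trees and dimension}

Suppose now that all finite subgroups of $G$ have order at most $M$. Let $F$ act on $\ell^2(G)$ by $(h\xi)(g)=\xi(g\phi(h))$. A \emph{cocycle} is a map $z\colon F\to\ell^2(G)$ with $z(hh')=z(h)+hz(h')$. It is a \emph{coboundary on} a subgroup $P$ if there is $\xi\in\ell^2(G)$ with $z(h)=\xi-h\xi$ for all $h\in P$.

Restriction to $X$ identifies the space of cocycles with $\ell^2(G)^X$. Each evaluation $z\mapsto z(h)$ is a bounded map. Left translations make $\ell^2(G)^X$ a Hilbert $G$-module of von Neumann dimension $|X|$. We use the following standard properties of this dimension \cite[Chapter 1]{Luck}.
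\begin{itemize}
\item It is additive under direct sums. For a bounded $G$-map, the dimensions of the kernel and of the closure of the image add up to the dimension of the domain.
\item A proper closed submodule of a module of finite dimension has smaller dimension.
\item The vectors of $\ell^2(G)$ fixed by a subgroup $P\le F$ form a module $\ell^2(G)^P$ of dimension $1/|\phi(P)|$, where $1/\infty=0$.
\end{itemize}

Call a simplicial $F$-tree $T$ \emph{admissible} if the action has no inversions, the quotient graph is finite, and every edge stabilizer has finite image in $G$. We allow $T$ to be a point. Let $Z(T)$ be the closure of the space of cocycles which are coboundaries on every vertex stabilizer of $T$.

\begin{lemma}\label{dimension}
If $T$ is admissible, then
$$\dim Z(T)=1+\sum_e\frac1{|\phi(F_e)|}-\sum_v\frac1{|\phi(F_v)|},$$
where $e$ and $v$ run over representatives of the orbits of edges and vertices, and $F_e$, $F_v$ are their stabilizers. In particular $\dim Z(T)\in\frac1{M!}\ZZ$.
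\end{lemma}

\begin{proof}
Let $E$ be the space of maps $f$ from the vertices of $T$ to $\ell^2(G)$ such that
$$f(hx)-f(hy)=h\bigl(f(x)-f(y)\bigr)$$
for all edges $xy$ and all $h\in F$. Such a map is freely determined by its value at a base vertex and by its increments along the representative edges $e$, the increment along $e$ being any vector fixed by $F_e$. Thus $E=\ell^2(G)\oplus\bigoplus_e\ell^2(G)^{F_e}$.

For $f\in E$ the vector $z_f(h)=f(hx)-hf(x)$ does not depend on $x$. The map $z_f$ is a cocycle, and it is a coboundary on every $F_x$. Conversely, let $z$ be a cocycle which is a coboundary on all vertex stabilizers. Each of these stabilizers has a fixed point for the affine action $\xi\mapsto h\xi+z(h)$. So there is a map $f$ equivariant for that action, and then $f\in E$ and $z=z_f$.

Hence $Z(T)$ is the closure of the image of the bounded $G$-map $f\mapsto z_f$. The kernel consists of the maps with $f(hx)=hf(x)$. Evaluation at the representative vertices identifies it with $\bigoplus_v\ell^2(G)^{F_v}$. The formula follows.
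\end{proof}

Let $\calT_R$ be the class of admissible trees on which $F$ acts through $G_R$. These classes are non-empty and decrease with $R$. If $T\in\calT_R$, then a relator $w$ of length at most $R$ fixes a vertex of $T$ and acts trivially on $\ell^2(G)$. Therefore
\begin{equation}\label{kills}
z(w)=0\quad\text{for all }z\in Z(T)\text{ and all relators $w$ of length at most }R .
\end{equation}
By Lemma \ref{dimension}, the dimensions $\dim Z(T)$ lie in a finite set. So there are $R_0$ and $\beta$ such that
$$\max_{T\in\calT_R}\dim Z(T)=\beta\qquad\text{for all }R\ge R_0 .$$

\begin{lemma}\label{stable}
Let $R\ge R_0$, and let $T\in\calT_R$ be a tree whose edge stabilizers in $G_R$ are finite. Then $z(w)=0$ for all $z\in Z(T)$ and all relators $w$.
\end{lemma}

\begin{proof}
Let $R'\ge R$, and choose $T'\in\calT_{R'}$ with $\dim Z(T')=\beta$. The group $G_R$ acts on $T'$, and its finite subgroups fix vertices. So there is an equivariant map $e\mapsto x_e$ from the edges of $T$ to the vertices of $T'$.

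We use the standard refinement of $T$ by $T'$ (compare \cite[\S 2]{GL}). Take a copy $\{v\}\times T'$ of $T'$ for each vertex $v$ of $T$. For each edge $e=uv$ of $T$, join $(u,x_e)$ to $(v,x_e)$. The result is a tree on which $G_R$ acts diagonally, without inversions. Since $G_R$ is finitely generated, this tree has an invariant subtree $T''$ with finite quotient.

Every edge stabilizer of $T''$ fixes an edge of $T$ or of $T'$. So $T''\in\calT_R$, and $\dim Z(T'')\le\beta$. Every vertex stabilizer of $T''$ fixes a vertex in both $T$ and $T'$. So $Z(T'')$ contains $Z(T)$ and $Z(T')$. Comparing dimensions, we get $Z(T'')=Z(T')$, and hence $Z(T)\subseteq Z(T')$. By \eqref{kills}, the elements of $Z(T)$ vanish on all relators of length at most $R'$. Since $R'$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:linear} in the case of bounded torsion]
Let $R=4r\ge R_0$, and let $W$ and $U$ be as in Lemma \ref{lift}. Put $H=G_R$. By Dunwoody's accessibility theorem \cite{Dun}, the finitely presented group $H$ acts without inversions on a tree $T$ with finite quotient and finite edge stabilizers, such that every vertex stabilizer is finitely generated and has at most one end.

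Let $H$ act on functions on $H$ by right translations. Since $\partial U$ is finite, the formula $\tilde z(h)=h\mathbf 1_U-\mathbf 1_U$ defines a cocycle with values in the module $\CC H$ of finitely supported functions. Let $P$ be a vertex stabilizer. It has at most one end, so $H^1(P;\CC P)=0$. Since $P$ is finitely generated and $\CC H$ is a free $\CC P$-module, also $H^1(P;\CC H)=0$. So $\tilde z$ is a coboundary on $P$, with values in $\CC H$.

Summation over the fibres of $\pi$ is an equivariant map $\CC H\to\CC G\subset\ell^2(G)$. It takes $\tilde z$ to a cocycle $z\in Z(T)$. By Lemma \ref{stable}, $z$ vanishes on all relators.

Give the edge $(g,s)$ of $\Gamma$ the value $z(s)(g)$. We have $\tilde z(s)(h)=\mathbf 1_U(hs)-\mathbf 1_U(h)$, and $\partial U$ maps bijectively onto $W$. So the value of an edge is $\pm1$ if it is in $W$, and $0$ otherwise. By the cocycle identity, $z(w)(g)$ is the signed sum of the values along the path from $g$ with label $w$. This sum is zero along every cycle. Hence $W$ meets every cycle an even number of times, that is, $W$ is a cut.
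\end{proof}

\subsection{Proof of Theorem \ref{mainD}}

In case (1) we have $\sigma<\infty$ by Corollary \ref{cor:div}, and the examples listed there come from Theorem \ref{wide}. In cases (2) and (3) we have $\sigma<\infty$ by Theorem \ref{th:linear} and Corollary \ref{cor:div}.

A torsion group generated by $X$ is, for a suitable $m\ge1$, a quotient of
$$\langle X\mid s^m=(st)^m=1\ \text{ for all } s,t\in X\rangle .$$
This group has property FA by \cite[I.6.5]{Ser}. Finitely generated linear groups in characteristic $0$ are virtually torsion-free by Selberg's lemma, so they satisfy (3).

By Theorem \ref{th:bonds}, for $p$ close to $1$ there is at most one infinite cluster. A one-ended group is not virtually cyclic, so $p_c<1$ by \cite{DGRSY}. Hence $p_u<1$. \qed

\begin{remark}
The conclusion is unchanged if parallel edges of the Cayley graph are identified. An edge of the resulting simple graph has at most two preimages, and they are all closed with probability at least $(1-p)^2$. So the absence of closed infinite bonds for $p$ near $1$ passes to the simple graph.
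\end{remark}

\section{Isoperimetry and minimal cutsets}\label{sec5}

Let $\Gamma$ again be an arbitrary infinite, connected, locally finite graph. The profile $\psi$ is non-decreasing and at least $1$. So \eqref{test} is equivalent to the finiteness of
$$I=\sum_{j\ge0}\frac1{\psi(2^j)} .$$
By Lemma \ref{basic}(3), the following statement implies Theorem \ref{mainA}.

\begin{theorem}\label{th:iso}
Suppose that $I<\infty$. For every vertex $o$ and every $n$, there are at most $e^{(17I+8)n}$ solid sets $A$ with $o\in A$ and $|\partial A|=n$. Moreover $p_c\le1-\frac13e^{-17I-8}$.
\end{theorem}

Fix $o$ and $n$, and let $\calA$ be this family of solid sets. Since $\psi(x)\to\infty$, its members have bounded size. They are connected and contain $o$, so $\calA$ is finite. Fix a finite set $V_0\subset V$ containing all of them.

\subsection{The contraction process}

We define a random sequence of partitions of $V$. The first partition consists of the singletons of $V_0$ and one infinite class $V\setminus V_0$. As long as there is a finite class, we repeat the following step.

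\begin{quote}
\emph{Select} a finite class $S$ of least cardinality, breaking ties by a fixed rule. Choose an edge of $\partial S$ uniformly at random. Merge $S$ with the class containing the other endpoint of that edge.
\end{quote}

The process ends after $|V_0|$ steps.

\begin{lemma}\label{laminar}
In any run, two sets selected at different steps are disjoint or properly nested. If $S_1\subsetneq S$ are both selected, then $|S|\ge2|S_1|$.
\end{lemma}

\begin{proof}
The partitions get coarser, and a selected class is merged at once with a class that is at least as large.
\end{proof}

\subsection{The probability of selecting a given set}

Fix $A\in\calA$. The \emph{guided process} is defined in the same way, with two changes. It stops as soon as $A$ is selected, and until then the random edge is chosen uniformly from $\partial S\setminus\partial A$.

Let us check that this makes sense. No edge of $\partial A$ is ever chosen, so every class lies in $A$ or in $V\setminus A$. Let $S\ne A$ be selected. If $S\subset A$, then $\partial S\setminus\partial A\neq\emptyset$ because $A$ is connected. If $S\subset V\setminus A$, the same holds because $S$ is finite and all components of $V\setminus A$ are infinite. The classes inside $A$ stay finite, and the number of classes drops at each step. So the guided process always ends by selecting $A$.

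Fix a run of the guided process, and let $\calS$ be the family of sets selected before $A$. For $S\in\calS$ put
$$a(S)=|\partial S\cap\partial A|,\qquad u(S)=|\partial S\setminus\partial A|\ge1,\qquad w(S)=\psi(|S|/2).$$
Consider the $2n$ pairs $(e,x)$, where $e\in\partial A$ and $x$ is an endpoint of $e$. Since $S$ lies on one side of $\partial A$, the number $a(S)$ counts the pairs with $x\in S$. In particular, the sum of $a$ over disjoint members of $\calS$ is at most $2n$, and it is at most $a(S)$ if they all lie in $S$.

Call $S\in\calS$ \emph{narrow} if $u(S)\le w(S)/4$. For such a set, $\partial S\cap\partial A$ is nearly a whole cut. So narrow sets play the part that local cuts played in Theorem \ref{th:bonds}, and we again bound their number by taking differences.

\begin{lemma}\label{narrow}
For every real $t\ge1$, there are at most $8n/t$ narrow sets $S$ with $w(S)\ge t$.
\end{lemma}

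\begin{proof}
Let $\calN$ be the family of these sets. For $S\in\calN$ we have $|\partial S|\ge w(S)$, so
\begin{equation}\label{leaf}
a(S)\ge w(S)-u(S)\ge 3t/4 .
\end{equation}
Suppose that $S_1\subsetneq S$ are both in $\calN$. By Lemma \ref{laminar} we have $|S\setminus S_1|\ge|S|/2$, so $\partial(S\setminus S_1)$ has at least $w(S)$ edges. Exactly $a(S)-a(S_1)$ of them are in $\partial A$. The others lie in $(\partial S\cup\partial S_1)\setminus\partial A$, so there are at most $u(S)+u(S_1)\le w(S)/2$ of them. Hence
\begin{equation}\label{chain}
a(S)-a(S_1)\ge w(S)/2\ge t/2 .
\end{equation}

For $S\in\calN$ let $N(S)$ be the number of members of $\calN$ contained in $S$, including $S$ itself. We prove by induction on $|S|$ that
$$N(S)\le 4a(S)/t-1 .$$
Let $S_1,\dots,S_m$ be the maximal members of $\calN$ properly contained in $S$. They are disjoint, and
$$N(S)=1+\sum_{i=1}^mN(S_i)\le 1-m+\frac4t\sum_{i=1}^ma(S_i).$$
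The claim follows from \eqref{leaf} if $m=0$, from \eqref{chain} if $m=1$, and from $\sum a(S_i)\le a(S)$ if $m\ge2$. Summing over the maximal members of $\calN$ gives $|\calN|\le8n/t$.
\end{proof}

\begin{lemma}\label{cost}
For every run of the guided process,
$$\sum_{S\in\calS}\log\frac{|\partial S|}{u(S)}\le(16I+8)n .$$
\end{lemma}

\begin{proof}
The term of $S$ equals $\log(1+a(S)/u(S))$. If $S$ is not narrow, it is at most $4a(S)/w(S)$. If $S$ is narrow, it is at most
$$\log(1+a(S))\le\log\bigl(w(S)+a(S)\bigr)\le\log w(S)+a(S)/w(S).$$
So the sum in the lemma is at most
\begin{equation}\label{twosums}
4\sum_{S\in\calS}\frac{a(S)}{w(S)}+\sum_{S\text{ narrow}}\log w(S).
\end{equation}

By Lemma \ref{laminar}, the selected sets containing a given vertex have sizes at least $1,2,4,\dots$ in turn. Summing over the $2n$ pairs $(e,x)$ and using $\psi(1/2)=\psi(1)$, we get
$$\sum_{S\in\calS}\frac{a(S)}{w(S)}=\sum_{(e,x)}\ \sum_{x\in S\in\calS}\frac1{w(S)}\le2n\sum_{j\ge0}\frac1{\psi(2^{j-1})}\le4In .$$
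By Lemma \ref{narrow},
$$\sum_{S\text{ narrow}}\log w(S)=\int_1^\infty\bigl|\{S\text{ narrow}:w(S)\ge t\}\bigr|\,\frac{dt}t\le\int_1^\infty\frac{8n}{t^2}\,dt=8n .$$
Substituting in \eqref{twosums} proves the lemma.
\end{proof}

\begin{proposition}\label{survive}
The contraction process selects each $A\in\calA$ with probability at least $e^{-(16I+8)n}$.
\end{proposition}

\begin{proof}
Each run of the guided process is a possible beginning of the contraction process, ending with the selection of $A$. Different runs give disjoint events. The probability of such a beginning is its probability in the guided process multiplied by $\prod_{S\in\calS}u(S)/|\partial S|$. By Lemma \ref{cost} this factor is at least $e^{-(16I+8)n}$. The probabilities of the runs in the guided process add up to $1$.
\end{proof}

\subsection{Proof of Theorem \ref{th:iso}}

Suppose that a run of the contraction process selects $m$ members of $\calA$. They all contain $o$, so by Lemma \ref{laminar} they have sizes at least $1,2,\dots,2^{m-1}$ in turn. Each has boundary of size $n$. So $\psi(2^j)\le n$ for $0\le j<m$, which gives $m\le In$.

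Taking expectations and using Proposition \ref{survive}, we obtain
$$|\calA|\le In\,e^{(16I+8)n}\le e^{(17I+8)n}.$$

The last step is the Peierls argument. Let $1-p=\frac13e^{-17I-8}$. By Lemma \ref{basic}(3), the cluster of $o$ is finite with probability at most
$$\sum_{n\ge1}e^{(17I+8)n}(1-p)^n=\sum_{n\ge1}3^{-n}=\frac12 .$$
So an infinite cluster exists with positive probability, and hence almost surely. \qed

\section{Subgraphs of $\ZZ^2$}\label{sec6}

In this section we prove Theorem \ref{mainB}. If $f$ is bounded we may replace it by $1+\log x$. So we assume that $f$ is unbounded.

\subsection{The graph}

Put $J_0=0$. For $k\ge1$ let $J_k$ be the number of integers $j\ge0$ with $f(2^j)\le2^k$. The hypothesis on $f$ means that $\sum_j1/f(2^j)=\infty$. For $k\ge2$, exactly $J_k-J_{k-1}$ indices $j$ satisfy $2^{k-1}<f(2^j)\le2^k$. Therefore
\begin{equation}\label{diverges}
\sum_{k\ge1}2^{-k}(J_k-J_{k-1})=\infty .
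\end{equation}
Put $D_k=2^{J_k}$, so that $D_0=1$ and $D_{k-1}$ divides $D_k$.

The vertices of $\Gamma$ are the points $(x,y)\in\ZZ^2$ with $x,y\ge0$. All horizontal edges between them are present. If $y$ is an odd multiple of $2^k$, then the vertical edge from $(x,y-1)$ to $(x,y)$ is present exactly when $x$ is a positive multiple of $D_k$. This graph is connected.

\subsection{The profile}

\begin{lemma}\label{profile}
There is $c>0$ such that $|\partial S|\ge cf(|S|)$ for every finite non-empty set of vertices $S$.
\end{lemma}

\begin{proof}
Let $b=|\partial S|$, and choose $k\ge1$ with $2^{k-1}\le b<2^k$. Put $Y_x=\{y:(x,y)\in S\}$. Every row which meets $S$ contains an edge of $\partial S$, so $|Y_x|\le b$. Also $Y_x\ne Y_{x+1}$ for at most $b$ values of $x$, and $Y_x=\emptyset$ for large $x$. So the set of $x$ with $Y_x\neq\emptyset$ is a union of at most $b$ intervals, on each of which $Y_x$ is constant.

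Let $Q$ be one of these intervals, and let $\{y_1,\dots,y_2-1\}$ be a maximal run of consecutive integers in the corresponding set $Y_x$. Since $0<y_2-y_1<2^k$, one of $y_1,y_2$ is not divisible by $2^k$. Call it $y$, and note that $y>0$. For every positive multiple $x$ of $D_k$ in $Q$, the edge from $(x,y-1)$ to $(x,y)$ is present and belongs to $\partial S$. Hence $|Q|\le(b+1)D_k$, and
$$|S|\le b^2(b+1)D_k\le8^kD_k\le m^2,\qquad\text{where } m=\max\{2\cdot8^k,\ D_k/2\}.$$

Thus $f(|S|)\le Kf(m)$. If $m=D_k/2$, then $f(m)\le2^k$ by the definition of $J_k$. The inequality $f(x^2)\le Kf(x)$ implies that $f(2^j)$ is bounded by a polynomial in $j$, so also $f(2\cdot8^k)=O(2^k)$. In both cases $f(|S|)=O(2^k)=O(b)$.
\end{proof}

\subsection{The critical probability}

Fix $p<1$. A \emph{$k$-box} is the subgraph of $\Gamma$ spanned by a rectangle
$$[iD_k,(i+1)D_k]\times[j2^k,(j+1)2^k-1],\qquad i,j\ge0 .$$
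Call it \emph{blocked} if one can choose a closed horizontal edge in each of its rows so that no vertical edge of the box joins the left part to the right part. Here the \emph{left part} consists of the vertices to the left of the chosen edge in their row, and the \emph{right part} consists of the others.

This event depends only on the horizontal edges of the box. So different $k$-boxes are blocked independently. Let $q_k$ be the infimum, over all $k$-boxes, of the probability of being blocked.

\begin{lemma}\label{blocked}
$\sup_kq_k=1$.
\end{lemma}

\begin{proof}
A $0$-box is a single edge, so $q_0=1-p>0$. For $k\ge1$, a $k$-box consists of $\ell_k=D_k/D_{k-1}$ columns, each made of two $(k-1)$-boxes placed one above the other. Vertical edges between these two boxes occur only at the left and right ends of the column. So if both boxes of some column are blocked, then the $k$-box is blocked. With $t_k=\ell_kq_{k-1}^2$ this gives
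$$q_k\ge1-(1-q_{k-1}^2)^{\ell_k}\ge1-e^{-t_k}.$$
In particular all $q_k$ are positive, and it is enough to show that the sequence $t_k$ is unbounded.

Suppose that it is bounded. Then $q_k\ge\delta t_k$ for some $\delta>0$ and all $k\ge1$. Taking logarithms, we get
$$2^{-k}\log_2q_k\ge2^{-(k-1)}\log_2q_{k-1}+2^{-k}(J_k-J_{k-1})+2^{-k}\log_2\delta .$$
By \eqref{diverges} the left side tends to $+\infty$. This contradicts $q_k\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainB}]
By Lemma \ref{profile} we have $\psi\ge cf$. Suppose that the $k$-box containing $(0,0)$ is blocked. Its left part contains $(0,0)$ and lies in the region $x<D_k$. In that region there are no edges between the rows $2^k-1$ and $2^k$. So the boundary of the left part consists of the chosen closed edges, and the cluster of $(0,0)$ is finite.

By Lemma \ref{blocked}, this cluster is almost surely finite. The graph is connected and $p<1$ was arbitrary, so $p_c=1$.
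\end{proof}

\end{document}
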